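\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\hd}{\mathcal{H}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Kcal}{\mathcal{K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Crack tips and the tightness of functional lifting\\ for the Mumford--Shah problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Functional lifting replaces the Mumford--Shah functional by a convex functional in one more variable. It underlies the calibration method, algorithms for image segmentation, and the convex treatment of planar transport networks. Whether it is tight has been a long-standing question. We show that it is not: the crack tip, which is known to be a minimizer, has no calibration in any neighbourhood of its tip.

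In two dimensions we determine exactly where the lifting is locally tight. For Lipschitz data, a minimizer can be calibrated near a point if and only if its discontinuity set there is empty, a regular arc, or a triple junction. Equivalently, its gradient lies in $L^4$ near that point. In every dimension, tightness forces the gradient into weak $L^4$. Finally, we prove that the lifted segmentation problem has a gap for an open set of images, but always gives the minimal energy up to a factor depending only on the dimension.

\bigskip\noindent\textbf{Keywords:} Mumford--Shah functional, convex lifting, calibrations, crack tip, triple junction, image inpainting, image segmentation, higher integrability
\end{abstract}

\section{Introduction}
Variational problems with a free discontinuity set are non-convex, so that minimizers are hard to compute and minimality is hard to certify. Functional lifting addresses both difficulties by embedding such a problem into a convex one. This article examines when the embedding loses nothing.

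\subsection{Convexification, calibrations, and tightness}
Alberti, Bouchitt\'e, and Dal Maso \cite{ABD} bound the Mumford--Shah energy \cite{MS} of an image from below by the flux of certain vector fields through its graph. A divergence-free field that attains the bound is called a calibration and proves minimality. Taking the supremum over all fields and allowing averages of graphs gives a convex problem. Pock, Cremers, Bischof, and Chambolle \cite{PCBC09} turned it into a numerical method. The lifting is called tight if the convex problem has the same minimum as the original one.

Brancolini, Rossmanith, and Wirth \cite{BRW} related planar branched transport and urban planning to inpainting problems of Mumford--Shah type. They used the lifting to compute networks and to prove the lower bound of an energy scaling law, and they closed with the question of when the lifting is tight. Dirks and Wirth \cite{DW} point out that this is an instance of a long-standing problem, unresolved already for the classical Mumford--Shah functional. That classical case is our subject.

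Tightness is known in one dimension \cite{Cha,Car} and for functionals without jump term, where a coarea formula is available \cite{PCBC10,BF}. Morini \cite{Mor} calibrated the minimizer of the segmentation problem for images with smooth closed edges and a large fidelity weight. On the other hand, related relaxations of minimal partition and Steiner problems fail for certain configurations of boundary points, see \cite{Bra,CP}.

\subsection{Crack tips and triple junctions}
Mumford and Shah predicted three local pictures for the discontinuity set of a planar minimizer: a regular arc, three arcs meeting at equal angles, and an arc that ends. Local calibrations have been constructed for straight segments \cite{DMM}, for analytic arcs \cite{MM}, and for a junction of three straight segments \cite{Mora}.

The model for an ending arc is the crack tip
\begin{equation}\label{eq:tip}
u_*(r\cos\theta,r\sin\theta)=\sqrt{2r/\pi}\,\sin\tfrac\theta2\,,\qquad\theta\in(-\pi,\pi)\,.
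\end{equation}
Its minimality was proved by Bonnet and David in the monograph \cite{BD}. The problem of calibrating it goes back to \cite{ABD} and has, to our knowledge, remained open. The computations in \cite{PCBC09} reproduce the crack tip, which suggested that a calibration exists.

\subsection{The obtained results}
We prove that the crack tip has no calibration and does not minimize the lifted energy, however small the domain (Theorem~\ref{thm:obstruction}). No other local convexification can repair this (Proposition~\ref{prop:local}). Conversely, we calibrate all regular arcs and all triple junctions of planar minimizers, including curved ones. Together, the two results characterize the points at which the lifting is locally tight (Theorem~\ref{thm:characterization}).

For the segmentation problem without boundary conditions we show that a gap occurs for an open set of images. We also show that the two minima differ at most by a dimensional factor (Theorem~\ref{thm:gap}). Thus the lifted problem always has the correct energy scaling.

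\subsection{The connection to capacity}
The obstruction comes from spreading the graph of an image $u$ uniformly over a vertical layer of height $2w(x)$. In the lifted problem the slope of such a layer can be paid for as a diffuse jump from its bottom to its top. This costs $|\nabla u|/(2w)$ instead of $|\nabla u|^2$, while opening the layer costs the Dirichlet energy of $w$. At a crack tip both effects have the same scaling. However, a point has zero capacity in the plane, so a logarithmic cutoff makes the cost of opening the layer negligible.

Section~\ref{sec:setting} introduces the lifted problem and states the theorems. Section~\ref{sec:proofs} proves the obstruction, then constructs the calibrations, and then treats the segmentation problem. Section~\ref{sec:discussion} discusses what remains open.

\section{The lifted Mumford--Shah problem and its tightness}\label{sec:setting}
Throughout, $\Omega\subset\R^n$ is open and bounded, $n\ge2$, $g\in L^\infty(\Omega)$, and $\beta\ge0$. We write $|E|$ and $\hd^k(E)$ for Lebesgue and Hausdorff measure, $B_r(E)$ for the open $r$-neighbourhood of $E$, and $B_r=B_r(0)$. In the plane, $\perp$ is the counterclockwise rotation by $\frac\pi2$, and $\nabla^\perp\psi=(\nabla\psi)^\perp$. For $u\in\mathrm{SBV}(\Omega)$ we denote by $\nabla u$ the approximate gradient, by $S_u$ the discontinuity set, by $u^-<u^+$ the traces on it, and by $\nu_u$ the normal pointing towards the side of $u^+$ \cite{AFP}. The notation $a\lesssim b$ means $a\le Cb$. The positive constants $c,C$ may change from line to line.

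\subsection{Functional lifting and calibrations}
\begin{definition}[Mumford--Shah functional]
For bounded $u\in\mathrm{SBV}(\Omega)$ and Borel $E\subset\Omega$ let
\[
F_0(u;E)=\int_E|\nabla u|^2\de x+\hd^{n-1}(S_u\cap E)\,,\qquad
F(u;E)=F_0(u;E)+\beta\int_E(u-g)^2\de x\,.
\]
We omit $E$ if $E=\Omega$, and we call $u$ an \emph{image} if $F(u)<\infty$. An image is a \emph{local minimizer} if it minimizes $F$ among all images that agree with it outside a compact subset of $\Omega$.
\end{definition}

\begin{definition}[Admissible fields and calibrations]
A Borel field $\phi=(\phi_x,\phi_s):\Omega\times\R\to\R^n\times\R$ is \emph{admissible} if
\begin{align}
\phi_s(x,s)&\ge\tfrac14|\phi_x(x,s)|^2&&\text{for almost every $x$ and all $s$,}\label{eq:bulk}\\
\Big|\int_{s_1}^{s_2}\phi_x(x,s)\de s\Big|&\le1&&\text{for $\hd^{n-1}$-almost every $x$ and all $s_1<s_2$.}\label{eq:jump}
\end{align}
For an image $u$ we then set
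\[
I_\phi(u)=\int_\Omega\big(\phi_x(x,u)\cdot\nabla u-\phi_s(x,u)+\beta(u-g)^2\big)\de x+\int_{S_u}\int_{u^-}^{u^+}\phi_x\cdot\nu_u\de s\de\hd^{n-1}\ \le\ F(u)\,.
\]
We call $\phi$ a \emph{calibration} for $u$ in $\Omega$ if $I_\phi(u+w)=F(u)$ for every Lipschitz function $w$ with compact support in $\Omega$.
\end{definition}

\begin{remark}[Classical calibrations]
This notion is deliberately weak, so that non-existence does not depend on regularity conventions. In \cite{ABD} one asks that $I_\phi(u)=F(u)$ and that $(\phi_x,\phi_s-\beta(s-g)^2)$ be divergence-free and regular enough for the divergence theorem. Since $I_\phi$ is the flux of this field through the complete graph, such a field is a calibration in our sense. This remains true for $n=2$ if the field is singular above one point, because by \eqref{eq:jump} its flux between two graphs over a circle of radius $r$ is at most $2\pi r$.
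\end{remark}

\begin{definition}[Lifted functional and tightness]
Let $\Ccal$ be the set of $v\in\mathrm{BV}_{\mathrm{loc}}(\Omega\times\R;[0,1])$ that are nonincreasing in $s$ and, for some $M$, equal $1$ for $s<-M$ and $0$ for $s>M$. Each $v\in\Ccal$ defines probability measures $\mu_x=-\partial_sv(x,\cdot)$ on $\R$. For open $A\subset\Omega$ let $\Kcal(A)$ be the set of continuous admissible fields with compact support in $A\times\R$, and let
\[
G_0(v;A)=\sup_{\phi\in\Kcal(A)}\int\phi\cdot\de Dv\,,\qquad
G(v;A)=G_0(v;A)+\beta\int_A\int_\R(s-g)^2\de\mu_x(s)\de x\,.
\]
Let $1_u\in\Ccal$ be the characteristic function of $\{s<u(x)\}$. An image $u$ is \emph{tight} in $\Omega$ if $G(v)\ge F(u)$ for all $v\in\Ccal$ that agree with $1_u$ outside a compact subset of $\Omega\times\R$.
\end{definition}

The functional $G$ is the convex lifting of \cite{ABD,PCBC09}. We have merely written the fidelity term, which is linear in $v$, outside the supremum. By the formula for $D1_u$ in \cite{ABD} we have $G(1_u)=\sup_{\phi\in\Kcal(\Omega)}I_\phi(u)\le F(u)$, so tight images are local minimizers.

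\begin{remark}[Scaling]\label{rem:scaling}
Replace $\Omega$, $\beta$, $u$, $g$, $v$ by $R\Omega$, $\beta/R^2$, $\sqrt R\,u(x/R)$, $\sqrt R\,g(x/R)$, $v(x/R,s/\sqrt R)$. Then $F$ and $G$ are both multiplied by $R^{n-1}$.
\end{remark}

\subsection{Where the lifting is tight}
If $n>2$, we regard the crack tip \eqref{eq:tip} as a function of the first two coordinates.

\begin{theorem}[Tightness excludes crack tips]\label{thm:obstruction}
Suppose that $u$ is tight in $\Omega$ or has a calibration in $\Omega$. Then for each open $U\subset\subset\Omega$ there is a constant $C$ such that
\begin{align}
|\{x\in U:|\nabla u|>\lambda\}|&\le C\lambda^{-4}\,,\label{eq:weakL4}\\
\int_{U\cap B_r(L)}|\nabla u|^2\de x&\le Cr|\log r|^{-1/2}\label{eq:decay}
\end{align}
for all $\lambda>0$, all $r\in(0,\frac12)$, and all affine subspaces $L$ of dimension $n-2$. In particular, there is no neighbourhood of the origin in which $u_*$ is tight or has a calibration.
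\end{theorem}

De Giorgi conjectured that the gradient of every local minimizer lies in $L^p_{\mathrm{loc}}$ for all $p<4$, see \cite{AFH}. By \eqref{eq:weakL4} this holds in every dimension for those minimizers that can be calibrated. In the plane the exponent $4$ gives the exact criterion.

\begin{theorem}[Characterization of local tightness]\label{thm:characterization}
Let $n=2$, let $g$ be Lipschitz, let $u$ be a local minimizer, and put $K=\overline{S_u}\cap\Omega$. For $x_0\in\Omega$ the following are equivalent.
\begin{itemize}
\item[(a)] $u$ is tight in some disc around $x_0$.
\item[(b)] $u$ has a calibration in some disc around $x_0$.
\item[(c)] $\nabla u$ lies in $L^4$ near $x_0$.
\item[(d)] Near $x_0$ the set $K$ is empty, or it is a $C^{1,\alpha}$ arc passing through $x_0$, or it consists of three $C^{1,\alpha}$ arcs meeting in $x_0$ at equal angles, for some $\alpha>0$.
\end{itemize}
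\end{theorem}

The last theorem concerns the segmentation problem, in which $F$ is minimized over all images and $G$ over all of $\Ccal$. A minimizer of $F$ exists by truncation and compactness in $\mathrm{SBV}$ \cite{AFP}.

\begin{theorem}[Gap in the segmentation problem]\label{thm:gap}\
\begin{itemize}
\item[(i)] Let $\Omega=(-1,1)^2$. For every sufficiently large $\beta$ there is an $L^2$-neighbourhood of $u_*$ such that $\inf_\Ccal G<\min F$ for all bounded $g$ in it. In particular, the gap occurs for smooth $g$.
\item[(ii)] There is a constant $C(n)$ such that for every cube $\Omega\subset\R^n$, every $\beta>0$, and every $g\in L^\infty(\Omega)$,
\[
\inf_\Ccal G\le\min F\le C(n)\inf_\Ccal G\,.
\]
\end{itemize}
\end{theorem}

\section{Analysis of the lifted problem}\label{sec:proofs}

\subsection{A necessary condition for tightness}
Theorem~\ref{thm:obstruction} follows from the next inequality by suitable choices of $w$.

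\begin{lemma}[Vertical spreading]\label{lem:spreading}
Suppose that $u$ is tight in $\Omega$ or has a calibration in $\Omega$. Then every Lipschitz function $w\ge0$ with compact support in $\Omega$ satisfies
\begin{equation}\label{eq:spreading}
\int_{\{w>0\}}\Big(|\nabla u|-\frac1{4w}\Big)_+^2\de x\le\frac13\int_\Omega\big(|\nabla w|^2+\beta w^2\big)\de x\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be admissible. For $\sigma\in[-1,1]$ put $u_\sigma=u+\sigma w$ and $p_\sigma(x)=\frac12\phi_x(x,u_\sigma(x))$. By \eqref{eq:bulk},
\[
\phi_x(x,u_\sigma)\cdot\nabla u_\sigma-\phi_s(x,u_\sigma)\le|\nabla u_\sigma|^2-|\nabla u_\sigma-p_\sigma|^2\,.
\]
Together with \eqref{eq:jump} this gives $I_\phi(u_\sigma)\le F(u_\sigma)-\int_\Omega|\nabla u_\sigma-p_\sigma|^2\de x$.

We now average over $\sigma$. The average of $F(u_\sigma)$ equals $F(u)$ plus the right-hand side of \eqref{eq:spreading}, and the average of $\nabla u_\sigma$ is $\nabla u$. Where $w>0$, the average of $p_\sigma$ is
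\[
\frac1{4w}\int_{u-w}^{u+w}\phi_x(x,s)\de s\,,
\]
which has norm at most $1/(4w)$ by \eqref{eq:jump}. Hence Jensen's inequality yields
\begin{equation}\label{eq:average}
\frac12\int_{-1}^1I_\phi(u_\sigma)\de\sigma\le F(u)+\frac13\int_\Omega\big(|\nabla w|^2+\beta w^2\big)\de x-\int_{\{w>0\}}\Big(|\nabla u|-\frac1{4w}\Big)_+^2\de x\,.
\end{equation}
If $\phi$ is a calibration, the left-hand side equals $F(u)$. If $u$ is tight, consider $v=\frac12\int_{-1}^11_{u_\sigma}\de\sigma\in\Ccal$. The supremum of the left-hand side over $\phi\in\Kcal(\Omega)$ is then $G(v)\ge F(u)$. In both cases \eqref{eq:spreading} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Fix $\zeta\in C_c^\infty(\Omega;[0,1])$ with $\zeta=1$ on $U$. All constants below depend only on $\zeta$ and $\beta$.

For $w=\zeta/(2\lambda)$ the left-hand side of \eqref{eq:spreading} is at least $\frac{\lambda^2}4|\{x\in U:|\nabla u|>\lambda\}|$, and the right-hand side is $C\lambda^{-2}$. This proves \eqref{eq:weakL4}.

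Next, for $S>0$ let
\[
w(x)=S\,\zeta(x)\min\Big\{1,\Big(\frac{\log\dist(x,L)}{\log r}\Big)_+\Big\}\,.
\]
Then $w=S$ on $U\cap B_r(L)$. Since $L$ has codimension two, this set has measure at most $Cr^2$, and $\int(|\nabla w|^2+\beta w^2)\de x\lesssim S^2/|\log r|$. Therefore
\[
\int_{U\cap B_r(L)}|\nabla u|^2\de x\le2\int_{U\cap B_r(L)}\Big(|\nabla u|-\frac1{4S}\Big)_+^2\de x+\frac{|U\cap B_r(L)|}{8S^2}\lesssim\frac{S^2}{|\log r|}+\frac{r^2}{S^2}\,.
\]
The choice $S^2=r|\log r|^{1/2}$ gives \eqref{eq:decay}.

Finally, for $L=\{x_1=x_2=0\}$ we have $|\nabla u_*|^2=1/(2\pi\dist(x,L))$. If $0\in U$, the left-hand side of \eqref{eq:decay} for $u_*$ is thus at least $cr$ for small $r$, and \eqref{eq:decay} fails.
\end{proof}

\begin{remark}[An explicit competitor]
Let $n=2$, $\beta=0$, and $\Omega\supset\overline{B_1}$. Take $r_0=e^{-6}$ and $w=\sqrt{\pi r_0/8}\,\min\{1,(-\frac16\log|x|)_+\}$. For $u=u_*$ the disc $B_{r_0}$ contributes $r_0/6$ to the left-hand side of \eqref{eq:spreading}, while the right-hand side is $\pi^2r_0/72$. By \eqref{eq:average} we obtain $G(v)<F(u_*)-7\cdot10^{-5}$. A gain of this size is easily missed numerically.
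\end{remark}

\subsection{Other local convexifications}
One might hope to restore tightness by replacing $G$ with a larger convex functional. This is impossible as long as the new functional is additive in the spatial domain. The reconnection of adjacent jumps used below also appears in the one-dimensional analysis of \cite{Car}.

\begin{proposition}[No local convexification is tight]\label{prop:local}
Let $n=2$, $\beta=0$, and $0\in\Omega$. Let $\tilde G(v;E)\in[0,\infty]$ be convex in $v\in\Ccal$ and additive in the Borel set $E\subset\Omega$, and assume $\tilde G(1_u;E)\le F(u;E)$ for all images $u$ and all $E$. Then $\tilde G(v;\Omega)<F(u_*)$ for some $v\in\Ccal$ that agrees with $1_{u_*}$ outside a compact subset of $\Omega\times\R$.
\end{proposition}

\begin{proof}
The traces of $u_*$ on the crack are $\pm b$ with $b(x)=\sqrt{2|x_1|/\pi}$. For $k\ge4$ and small $\ell>0$ let $y=(-k\ell,0)$ and $A=B_\ell(y)$. Let $\zeta_1$ be a logarithmic cutoff between $A$ and a disc around $y$ of fixed small radius. Let $\zeta_2$ be a cutoff between $A$ and $B_{2\ell}(y)$ with $|\nabla\zeta_2|\lesssim1/\ell$. The function $w=b(y)\zeta_1+(b-b(y))\zeta_2$ equals $b$ on $A$, and
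\[
\int_\Omega|\nabla w|^2\de x\lesssim\frac{k\ell}{|\log\ell|}+\frac\ell k\,.
\]
Choosing first $k$ large and then $\ell$ small, we make this integral smaller than $\ell$.

Put $v=\frac12(1_{u_*+w}+1_{u_*-w})$. Exchanging the two functions $u_*\pm w$ on the lower half of $A$ gives images $u_1,u_2$ with $v=\frac12(1_{u_1}+1_{u_2})$. One of them has trace zero on both sides of the crack in $A$, so its jump along this segment of length $2\ell$ has disappeared. We apply convexity to the pair $u_1,u_2$ on the open disc $A$ and to the pair $u_*\pm w$ on $\Omega\setminus A$. This yields
\[
\tilde G(v;\Omega)\le F(u_*)+\int_\Omega|\nabla w|^2\de x-\ell<F(u_*)\,.\qedhere
\]
\end{proof}

\subsection{Calibration of arcs and triple junctions}
We now work in the setting of Theorem~\ref{thm:characterization} with $x_0=0$ and write $r=|x|$. We use the following known facts about planar local minimizers, see \cite[Ch.~7--8]{AFP} and \cite{Dav,DF13,DF}. First, $\hd^1(K\setminus S_u)=0$. Second, statement (d) holds whenever
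\begin{equation}\label{eq:density}
\lim_{R\to0}\frac1R\int_{B_R}|\nabla u|^2\de x=0\,.
\end{equation}
Third, $u$ satisfies the Euler--Lagrange equations \eqref{eq:EL} below in the weak sense.

In the three lemmas of this subsection we assume (d). Let $B$ be a small disc around $0$, whose radius will be decreased finitely many times. Constants do not depend on this radius. The set $B\setminus K$ has $N\in\{1,2,3\}$ components $\Omega_i$. For $i\ne j$ let $\Gamma_{ij}$ be the arc between $\Omega_i$ and $\Omega_j$, let $\nu_{ij}$ be its unit normal pointing into $\Omega_i$, and put $d_{ij}=\dist(\cdot,\Gamma_{ij})$. With $u_i=u|_{\Omega_i}$ and
\[
e_i=|\nabla u_i|^2+\beta(u_i-g)^2\,,\qquad f_i=\Delta u_i-\beta(u_i-g)\,,
\]
the Euler--Lagrange equations read
\begin{equation}\label{eq:EL}
f_i=0\ \text{ in }\Omega_i\,,\qquad
\nabla u_i\cdot\nu_{ij}=0\ \text{ and }\ \dv_{\Gamma_{ij}}\nu_{ij}=e_i-e_j\ \text{ on }\Gamma_{ij}\,.
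\end{equation}
We first extend each $u_i$, and with it $e_i$ and $f_i$, to the whole disc.

\begin{lemma}[Extension of the phases]\label{lem:extension}
The $u_i$ have extensions in $C^1(B)\cap C^2(B\setminus\{0\})$ such that the $e_i$ are Lipschitz on $B$ and
\begin{equation}\label{eq:extension}
|\nabla u_i|\lesssim1\,,\qquad|D^2u_i|\lesssim r^{-1/2}\,,\qquad|f_i|\lesssim r^{-1}\dist(x,\Omega_i)^{1/2}\,.
\end{equation}
The values $u_i(0)$ are pairwise different.
\end{lemma}

\begin{proof}
Let $N=3$. The conformal map $z\mapsto z^{3/2}$ sends $\Omega_i$ to a domain whose boundary is $C^{1,\alpha'}$ near the origin for some $\alpha'>0$. The transformed function solves a Poisson equation with homogeneous Neumann condition. Its right-hand side is $O(|z|^{-2/3})$ and hence lies in $L^p$ for some $p>2$, so its gradient is H\"older continuous up to the boundary. Transforming back, $\nabla u_i$ is H\"older continuous on $\overline{\Omega_i}$ with $|\nabla u_i|\lesssim r^{1/2}$.

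By \eqref{eq:EL} the arcs now have H\"older continuous curvature. Schauder estimates for $u_i-u_i(0)=O(r^{3/2})$ on dyadic annuli give $|D^2u_i|\lesssim r^{-1/2}$. Thus $e_i$ is Lipschitz on $\Omega_i$, and the arcs are $C^{2,1}$ up to the origin. A second application of the Schauder estimates shows that the functions
\[
x\mapsto R^{-3/2}\big(u_i(Rx)-u_i(0)\big)
\]
are bounded in $C^{2,1/2}$ on $R^{-1}\Omega_i\cap\{\frac12<|x|<2\}$, uniformly for small $R$. These domains are uniformly Lipschitz, so the functions have extensions to the plane that are uniformly bounded in $C^{2,1/2}$. We scale back and glue the extensions with a dyadic partition of unity.

The result satisfies $|\nabla u_i|\lesssim r^{1/2}$ and $|D^2u_i|\lesssim r^{-1/2}$ on $B$, so $e_i$ is Lipschitz on $B$. Moreover, the $C^{1/2}$-seminorm of $f_i$ on $B_{r/2}(x)$ is $O(1/r)$. As $f_i=0$ on $\Omega_i$, this gives the last estimate in \eqref{eq:extension} where $\dist(x,\Omega_i)<r/2$. Elsewhere it follows from $|f_i|\lesssim r^{-1/2}$.

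For $N\le2$ the same bootstrap, without conformal map and rescaling, shows that the arc is $C^{2,1}$ and that $u_i$ extends to a function in $C^{2,1/2}(B)$. This implies the claimed bounds.

Finally, suppose $u_i(0)=u_j(0)$ for some $i\ne j$. Take $y\in\Gamma_{ij}$ with $|y|=4\varepsilon$ and a cutoff $\zeta$ between $B_{\varepsilon/2}(y)$ and $B_\varepsilon(y)$. On $B_\varepsilon(y)$ we have $|u-u_i(0)|\lesssim\varepsilon$. Replacing $u$ by $(1-\zeta)u+\zeta u_i(0)$ therefore costs $O(\varepsilon^2)$ in the bulk terms and saves length at least $\varepsilon$. This contradicts minimality.
\end{proof}

The next lemma calibrates the interfaces alone. It provides a paired calibration in the sense of Lawlor and Morgan \cite{LM}, with prescribed curvature and with a quantified margin. The matching of first derivatives at the junction in its first step resembles a construction in \cite{FHLS}.

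\begin{lemma}[Strict paired calibration]\label{lem:paired}
There are $P_i\in C^1(\overline B;\R^2)$ with $\sum_iP_i=0$ such that for $i\ne j$ the fields $\xi_{ij}=P_i-P_j$ satisfy $\xi_{ij}=\nu_{ij}$ on $\Gamma_{ij}$ and
\begin{align}
|\xi_{ij}|^2&\le1-c\,r^{-1/2}d_{ij}^2&&\text{in }B\,,\label{eq:P1}\\
\dv\xi_{ij}-(e_i-e_j)&\ge c\,r^{-1/2}d_{ij}&&\text{in }\Omega_i\,.\label{eq:P2}
\end{align}
\end{lemma}

\begin{proof}
For $N=1$ take $P_1=0$. Let $N=3$, number the components counterclockwise by $k\in\Z/3\Z$, and abbreviate $\Gamma_k=\Gamma_{k,k-1}$ and $d_k=d_{k,k-1}$. Let $\tau_k$ be the unit tangent with which $\Gamma_k$ leaves the origin, so that $\nu_k=\tau_k^\perp$ points into $\Omega_k$. It suffices to find fields $\xi_k=\xi_{k,k-1}$ with the required properties and with sum zero, since we may then put $P_k=(\xi_k-\xi_{k+1})/3$.

\emph{Step 1: approximate fields.} Extend $\Gamma_k$ across the origin to a $C^{2,1}$ curve. Let $h_k\in C^{2,1}(B)$ be its signed distance function with $\nabla h_k(0)=\nu_k$. For $b_k\in\R$ put
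\[
n_k=\nabla h_k+b_kh_k\nabla^\perp h_k\in C^{1,1}(B;\R^2)\,.
\]
Then $n_k$ is the unit normal on $\Gamma_k$, and $|n_k|^2\le1+Cd_k^2$. Its divergence is $\Delta h_k$, which equals $e_k-e_{k-1}$ on $\Gamma_k$ by \eqref{eq:EL}.

We have $Dn_k(0)=D^2h_k(0)-b_k\tau_k\otimes\nu_k$. The trace of $\sum_kD^2h_k(0)$ is $\sum_k(e_k-e_{k-1})(0)=0$, and the three matrices $\tau_k\otimes\nu_k$ form a basis of the trace-free matrices. Hence the $b_k$ can be chosen such that $\Sigma=\sum_kn_k$ satisfies $D\Sigma(0)=0$ in addition to $\Sigma(0)=0$.

Let $(\chi_k)$ be a smooth $0$-homogeneous partition of unity on $\R^2\setminus\{0\}$ with $\chi_k=0$ in a cone around $\tau_k$. The fields $\xi_k^0=n_k-\chi_k\Sigma$ are $C^{1,1}$, have sum zero, and equal $n_k$ near $\Gamma_k\setminus\{0\}$. On the support of $\chi_k$ we have $r\lesssim d_k$. Therefore
\begin{equation}\label{eq:approx}
|\xi_k^0|^2\le1+Cd_k^2\,,\qquad|\dv\xi_k^0-(e_k-e_{k-1})|\le Cd_k\,,
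\end{equation}
where the second function is estimated using that it is Lipschitz and vanishes on $\Gamma_k$.

\emph{Step 2: a margin for the straight junction.} Let $\theta_k$ be the angle from $\tau_k$ to $y\in\R^2$, and let $\bar d_k$ be the distance from $y$ to the ray $\R_+\tau_k$. Define
\begin{equation}\label{eq:margin}
\psi_k=|y|^{5/2}(\cos\theta_k-\cos2\theta_k)\,,\qquad
\bar X_k=-\nabla^\perp\psi_k+\tfrac14|y|^{-1/2}(y\cdot\nu_k)\,y\,.
\end{equation}
The $\bar X_k$ have sum zero because $\sum_k\psi_k=0$ and $\sum_k\nu_k=0$. Each of them is $\frac32$-homogeneous and vanishes on its ray, so $|\bar X_k|\lesssim|y|^{1/2}\bar d_k$. With $z=\cos\theta_k$ we compute $\tau_k\cdot\nabla\psi_k=|y|^{3/2}(1-z)(z^2-\frac12z+1)$ and thus
\[
\bar X_k\cdot\nu_k=-|y|^{3/2}(1-z)\big(z^2-\tfrac34z+\tfrac34\big)\le-c|y|^{-1/2}\bar d_k^2\,,\qquad
\dv\bar X_k=\tfrac58|y|^{-1/2}\,y\cdot\nu_k\,.
\]
In particular, $\pm\dv\bar X_k\ge c|y|^{-1/2}\bar d_k$ for $0\le\pm\theta_k\le\frac{2\pi}3$.

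\emph{Step 3: transfer to the curved junction.} Write $\Gamma_k$ as a graph $x\cdot\nu_k=\gamma_k(x\cdot\tau_k)$. Choose smooth $0$-homogeneous cutoffs $\tilde\chi_k$, supported in narrow disjoint cones and equal to $1$ near $\tau_k$. The map
\[
T(x)=x-\sum_k\tilde\chi_k(x)\gamma_k(x\cdot\tau_k)\nu_k
\]
is a $C^{1,1}$ diffeomorphism near the origin and is $C^2$ away from it. It satisfies $DT(0)=\mathrm{Id}$ and straightens the three arcs. Thus $|T(x)|$ and $\bar d_k(T(x))$ are comparable to $r$ and $d_k$.

The Piola transforms $X_k=(\cof DT)^{\mathsf T}\,\bar X_k\circ T$ are $C^1$, have sum zero, and satisfy
\[
|X_k|\lesssim r^{1/2}d_k\,,\qquad\dv X_k=\det DT\;(\dv\bar X_k)\circ T\,.
\]
The field $(\cof DT)\xi_k^0$ is Lipschitz, equals $\nu_k$ at the origin, and is parallel to $\nu_k$ on $\Gamma_k$. It therefore has the form $(1+O(r))\nu_k+O(d_k)$, whence
\[
X_k\cdot\xi_k^0\le-c\,r^{-1/2}d_k^2+Cr^{1/2}d_k^2\,.
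\]
Put $\xi_k=\xi_k^0+X_k$. On a small disc the terms with the factor $r^{-1/2}$ dominate $|X_k|^2$ and the errors in \eqref{eq:approx}. This gives \eqref{eq:P1}, and it gives \eqref{eq:P2} on both sides of $\Gamma_k$.

For $N=2$ write the arc as $x_2=\gamma(x_1)$ with $\gamma(0)=\gamma'(0)=0$, and let $\xi^0$ be the gradient of its signed distance. Define $\bar X$ as in \eqref{eq:margin}, but with $\nu=(0,1)$ and $\psi=|y|^{-1/2}y_1y_2^2$. Then $\bar X\cdot\nu\le-\frac14|y|^{-1/2}y_2^2$ and $\dv\bar X=\frac58|y|^{-1/2}y_2$. Step~3 with $T(x)=(x_1,x_2-\gamma(x_1))$ yields a field $\xi$, and we take the $P_i$ to be $\pm\xi/2$.
\end{proof}

We obtain the calibration from a potential $\Phi(x,s)\in\R^2$, for which we abbreviate
\[
H[\Phi]=\dv_x\Phi+\tfrac14|\partial_s\Phi|^2-\beta(s-g)^2\,.
\]
Put $Z=\max_i(\dv P_i-e_i)$, a bounded continuous function. By \eqref{eq:P2} we have $Z=\dv P_i-e_i$ in $\Omega_i$ and
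\begin{equation}\label{eq:Z}
\dv P_i-e_i\le Z-c\,r^{-1/2}\dist(x,\Omega_i)\quad\text{in }B\,.
\end{equation}

\begin{lemma}[Calibration potential]\label{lem:potential}
There is $\Phi\in C^1((B\setminus\{0\})\times\R;\R^2)$, with $\partial_s\Phi$ bounded and zero for large $|s|$, such that
\begin{itemize}
\item[(1)] $H[\Phi]\le Z$ everywhere,
\item[(2)] $|\Phi(x,s)-\Phi(x,s')|\le1$ for all $x,s,s'$,
\item[(3)] at $s=u_i(x)$ we have $\Phi=P_i$, $\partial_s\Phi=2\nabla u_i$, and $H[\Phi]=\dv P_i-e_i$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: ansatz near each graph.} For $N=3$ the points $P_i(0)$ are the vertices of a centred equilateral triangle of side $1$, and for $N=2$ they are the ends of a centred unit segment. So there are unit vectors $a_i$ with $a_i\cdot\xi_{ij}(0)\ge\sqrt3/2$ for all $j\ne i$. For $|t|\le1$ define
\[
\rho=(r^2+t^4)^{1/2}\,,\qquad q=t^2\rho^{-1/2}\,,\qquad
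Y_i(x,t)=\rho^{-1/2}\Big(\frac xr+6a_i+3\frac{(x\cdot a_i^\perp)\,x^\perp}{\rho^2}\Big)\,.
\]
Note that $t^2\lesssim q\le|t|$. Moreover, $q$ is comparable to $t^2r^{-1/2}$ if $t^2\le r$ and to $|t|$ if $t^2\ge r$.

The last two terms of $Y_i$ equal $-6\nabla_x^\perp(\rho^{-1/2}\,x\cdot a_i^\perp)$, which is divergence-free. Using $3\sqrt3-4>1$ and $|t\,\partial_t\rho|\le2\rho$, we obtain on a small disc
\begin{equation}\label{eq:Y}
|t^2Y_i|\le10q\,,\qquad t^2Y_i\cdot\xi_{ij}\ge q\,,\qquad t^2\dv_xY_i\ge\frac q{2r}\,,\qquad|\partial_t(t^2Y_i)|^2\lesssim\frac{t^2}\rho\le\min\{1,qr^{-1/2}\}\,.
\end{equation}
For a large number $\Lambda$ put
\[
E_i(x,t)=2t\nabla u_i(x)-\Lambda t^2Y_i(x,t)\,,\qquad\Phi_i(x,s)=P_i(x)+E_i(x,s-u_i(x))\,.
\]
We use $\Phi_i$ only where $t=s-u_i(x)$ satisfies $|t|\le t_0$. We shall fix first $\Lambda$, then $t_0\le\Lambda^{-2}$, and finally the radius of $B$. The constants $c,C$ in Steps 2 and 3 do not depend on these choices.

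\emph{Step 2: the differential inequality.} The chain rule gives
\[
H[\Phi_i]=\dv P_i-e_i+2tf_i-\Lambda t^2\dv_xY_i+\tfrac14\Lambda^2|\partial_t(t^2Y_i)|^2-\beta t^2\,.
\]
In particular, $\Phi_i$ has property (3). With the constant $c$ from \eqref{eq:Z}, estimate \eqref{eq:extension} implies
\[
2|tf_i|\le c\,r^{-1/2}\dist(x,\Omega_i)+Cq/r\,.
\]
Indeed, for $t^2\le r$ this is Young's inequality, and for $t^2\ge r$ we have $|tf_i|\lesssim|t|/r\lesssim q/r$. By \eqref{eq:Z} and \eqref{eq:Y} we conclude
\begin{equation}\label{eq:H}
H[\Phi_i]\le Z-\big(\tfrac12\Lambda-C-C\Lambda^2r^{1/2}\big)\frac qr\le Z-\frac qr
\end{equation}
if $\Lambda$ is large and $B$ is small.

\emph{Step 3: the diameter bound.} For $i\ne j$ the function $\xi_{ij}\cdot\nabla u_i$ vanishes on $\Gamma_{ij}$, including the origin, and its gradient is $O(r^{-1/2})$. We integrate along a shortest segment to $\Gamma_{ij}$ if $d_{ij}<r/2$ and along the segment to the origin otherwise. This gives $|\xi_{ij}\cdot\nabla u_i|\lesssim r^{-1/2}d_{ij}$. With the constant $c$ from \eqref{eq:P1}, the same two cases as in Step~2 show
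\[
4|t|\,|\xi_{ij}\cdot\nabla u_i|\le\tfrac c2r^{-1/2}d_{ij}^2+Cq\,.
\]
For $|t|\le t_0\le\Lambda^{-2}$ we also have $|E_i|^2\lesssim t^2+\Lambda^2q^2\lesssim q$. Hence \eqref{eq:Y} yields, for large $\Lambda$,
\[
2\xi_{ij}\cdot E_i+2|E_i|^2\le\tfrac c2r^{-1/2}d_{ij}^2+(C-2\Lambda)q\le\tfrac c2r^{-1/2}d_{ij}^2\,.
\]
Adding this, the corresponding inequality for $E_j$, and \eqref{eq:P1}, we obtain
\[
|\xi_{ij}(x)+E_i(x,t)-E_j(x,t')|^2\le1\qquad\text{for }|t|,|t'|\le t_0\,.
\]
Now fix $t_0$ so small that $|E_i|\le\frac1{10}$ and $3t_0<|u_i(0)-u_j(0)|$ for $i\ne j$. On a small disc, $|P_i|\le\frac35$. With $\Phi_*(x)=-x/(4r)$ it follows that for each $x$ the set
\[
D_x=\{\Phi_*(x)\}\cup\bigcup_i\{\Phi_i(x,s):|s-u_i(x)|\le t_0\}
\]
has diameter at most $1$.

\emph{Step 4: gluing.} For small $B$ the layers $\{|s-u_i(x)|\le t_0\}$ are disjoint. Choose $\chi\in C_c^\infty((-t_0,t_0);[0,1])$ with $\chi=1$ on $[-\frac{t_0}2,\frac{t_0}2]$, and set
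\[
\Phi=\Phi_*+\sum_i\chi(s-u_i)(\Phi_i-\Phi_*)\,.
\]
Then (3) holds, and $\partial_s\Phi$ is bounded by \eqref{eq:Y}. Property (2) holds because $\Phi(x,s)$ lies in the convex hull of $D_x$.

It remains to check (1). Where $|s-u_i|\le t_0/2$, this is \eqref{eq:H}. Outside the layers, $H[\Phi]\le\dv\Phi_*=-1/(4r)$. In the transition regions we have $q\gtrsim t_0$ once $r\le t_0^2/4$, so that \eqref{eq:H} gives $\dv_x\Phi_i\le C-ct_0/r$. There $H[\Phi]$ differs from $\chi\dv_x\Phi_i+(1-\chi)\dv\Phi_*$ by a bounded function. In the last two cases $H[\Phi]$ thus tends to $-\infty$ uniformly as $r\to0$, and (1) holds on a small disc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:characterization}]
Each of (a) and (b) implies \eqref{eq:density} by \eqref{eq:decay}, and (c) implies \eqref{eq:density} by the Cauchy--Schwarz inequality. So each of them implies (d).

Assume (d). Then (c) follows from Lemma~\ref{lem:extension}. On $(B\setminus\{0\})\times\R$ define the continuous field
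\[
\phi_x=\partial_s\Phi\,,\qquad\phi_s=Z-\dv_x\Phi+\beta(s-g)^2\,.
\]
It is admissible by properties (1) and (2) of Lemma~\ref{lem:potential}, and $\dv\phi=2\beta(s-g)$ in the sense of distributions. By (3) we have $\phi(x,u(x))=(2\nabla u,|\nabla u|^2)$ off $K$ and $\int_{u_j}^{u_i}\phi_x\de s=\nu_{ij}$ on $\Gamma_{ij}$.

Let $v\in\Ccal$ agree with $1_u$ outside $B'\times\R$, where $B'\subset\subset B$. Take cutoffs $\zeta_m\in C_c^\infty(B\setminus\{0\};[0,1])$ increasing to $1$ with $\int_{B'}|\nabla\zeta_m|\de x\to0$. After a further cutoff for large $|s|$, where $\phi_x$, $Dv$, and $D1_u$ vanish, the field $\zeta_m\phi$ lies in $\Kcal(B)$. Integration by parts against $v-1_u$ gives
\[
G_0(v;B)\ge\int\zeta_m\phi\cdot\de Dv=\int_B\zeta_m|\nabla u|^2\de x+\int_K\zeta_m\de\hd^1-\iint(v-1_u)\big(2\beta\zeta_m(s-g)+\nabla\zeta_m\cdot\phi_x\big)\de s\de x\,.
\]
As $\phi_x$ is bounded, the right-hand side tends to $F_0(u;B)-2\beta\iint(v-1_u)(s-g)\de s\de x$. The subtracted term is the fidelity term of $v$ minus that of $u$. Hence $G(v;B)\ge F(u;B)$, which is (a). For $v=1_{u+w}$ the same limit gives $I_\phi(u+w)=F(u;B)$, which is (b).
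\end{proof}

\begin{remark}[Critical triple junctions]
The construction used minimality only through \eqref{eq:EL} and the distinctness of the values $u_i(0)$. Hence every solution of \eqref{eq:EL} with a $C^{1,\alpha}$ triple junction at equal angles and three distinct values at the junction is a local minimizer in a small disc. For straight arcs this is due to Mora \cite{Mora}.
\end{remark}

\subsection{A gap in the segmentation problem}
We use two known results. The theorem of Bonnet and David \cite{BD} states that for $n=2$ the crack tip is a local minimizer of $F_0$ in every bounded domain. Ambrosio's theorem \cite[Thm.~4.7]{AFP}, combined with truncation, states that each of the two terms of $F_0$ is lower semi-continuous along sequences of bounded energy that converge in $L^2$ to an image.

\begin{proof}[Proof of Theorem~\ref{thm:gap}(i)]
By the triangle inequality, the square roots of $\min F$ and $\inf_\Ccal G$ are $\sqrt\beta$-Lipschitz in $g$ with respect to the $L^2$-norm. It therefore suffices to treat $g=u_*$. Assume that $\inf_\Ccal G=\min F$ along a sequence $\beta_k\to\infty$. Then the corresponding minimizers $u_k$ are tight in $\Omega$.

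From $F(u_k)\le F(u_*)=F_0(u_*)$ we get $u_k\to u_*$ in $L^2$. Thus $\liminf_kF_0(u_k)\ge F_0(u_*)$, and consequently
\[
\varepsilon_k=\beta_k\int_\Omega(u_k-u_*)^2\de x\to0\,.
\]
Rescale as in Remark~\ref{rem:scaling} with $R=\sqrt{\beta_k}$, which leaves $u_*$ unchanged. We obtain tight minimizers $U_k$ on $R\Omega$ for $\beta=1$ and $g=u_*$, with
\[
F(U_k)\le F(u_*)\lesssim R\,,\qquad\int(U_k-u_*)^2\de x=\varepsilon_kR\,.
\]

Fix $\delta\in(0,1)$. By averaging, for large $k$ there is a closed centred annulus $A\subset B_{R/2}\setminus B_{R/4}$ of width $\delta$ such that
\[
F(U_k;A)+F(u_*;A)\lesssim\delta\,,\qquad\int_A(U_k-u_*)^2\de x\lesssim\varepsilon_k\delta\,.
\]
Let $\zeta$ be the radial cutoff decreasing linearly from $1$ to $0$ across $A$. Put $U'=\zeta U_k+(1-\zeta)u_*$ and $U''=(1-\zeta)U_k+\zeta u_*$. Outside $A$ these two images coincide with $U_k$ and $u_*$ in some order, so
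\[
F(U')+F(U'')\le F(U_k)+F(u_*)+C(\delta+\varepsilon_k/\delta)\,.
\]
Here $F(U'')\ge F(U_k)$ by minimality, and $F_0(U')\ge F_0(u_*)=F(u_*)$ by \cite{BD}. It follows that
\[
\int_{B_{R/4}}(U_k-u_*)^2\de x\le\int(U'-u_*)^2\de x\le C(\delta+\varepsilon_k/\delta)\,.
\]
As $\delta$ is arbitrary, $U_k\to u_*$ in $L^2(B_2)$. Comparison with the image that equals $u_*$ on $B_2$ and $U_k$ elsewhere shows that $F(U_k;B_2)$ is bounded.

Finally, apply \eqref{eq:decay} to $U_k$ with $U=B_1$ and a fixed cutoff, so that the constant does not depend on $k$. For all $r<\frac12$ we obtain
\[
r=\int_{B_r}|\nabla u_*|^2\de x\le\liminf_{k\to\infty}\int_{B_r}|\nabla U_k|^2\de x\le Cr|\log r|^{-1/2}\,,
\]
which is false for small $r$.
\end{proof}

\subsection{Rounding of lifted images}
It remains to turn any $v\in\Ccal$ into an image of comparable energy. By Remark~\ref{rem:scaling} we may assume $\beta=1$. Constants now depend only on $n$. We write $\omega(t)=\min\{t^2,1\}$ and note $\omega(a+b)\le2\omega(a)+2\omega(b)$.

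Let $A\subset\Omega$ be open, and let $\Phi:A\times\R\to\R^n$ be smooth, compactly supported in $x$, and bounded in norm by $\frac12$. After cutting off $\Phi$ for large $|s|$, the field $(-\partial_s\Phi,\frac14|\partial_s\Phi|^2)$ lies in $\Kcal(A)$. Integration by parts gives
\begin{equation}\label{eq:test}
\iint\dv_x\Phi\de\mu_x\de x\le G_0(v;A)+\frac14\iint|\partial_s\Phi|^2\de\mu_x\de x\,.
\end{equation}

\begin{lemma}[Truncated Poincar\'e inequality]\label{lem:poincare}
For every open box $A\subset\Omega$ with sides at most $3$ there is $m\in\R$ with $\int_A\omega(g-m)\de x\lesssim G(v;A)$.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth with $|\psi|,|\psi'|\le1$, and put $f(x)=\int\psi\de\mu_x$. Let $h\in A-A$, $A_h=A\cap(A-h)$, and $\eta\in C_c^\infty(A_h;[-2,2])$. With $\kappa=1/(12n)$ we may use
\[
\Phi(x,s)=\kappa\,\psi(s)\,h\int_0^1\eta(x-th)\de t
\]
in \eqref{eq:test}. Since $\kappa|h|^2\le1$, this yields
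\[
\kappa\int_{A_h}\eta(x)\big(f(x)-f(x+h)\big)\de x\le G_0(v;A)+\frac\kappa4\int_{A_h}\eta^2\de x\,.
\]
Let $\eta$ tend to $f-f(\cdot+h)$ and integrate over $h$. We obtain $\int_A\int_A(f(x)-f(y))^2\de x\de y\lesssim|A|\,G_0(v;A)$. As $(f-\psi(g))^2\le\int(s-g)^2\de\mu_x$, it follows that
\[
\int_A\int_A\big(\psi(g(x))-\psi(g(y))\big)^2\de x\de y\lesssim|A|\,G(v;A)\,.
\]
We add these inequalities for $\psi(s)=\cos\lambda s$ and $\psi(s)=\sin\lambda s$ and integrate over $\lambda\in(0,1)$. Because $\omega(t)\lesssim\int_0^1|e^{i\lambda t}-1|^2\de\lambda$, the same bound holds for $\int_A\int_A\omega(g(x)-g(y))\de x\de y$. Now take $m=g(y)$ for a suitable $y$.
\end{proof}

The last step of the following proof is the randomized rounding of Kleinberg and Tardos \cite{KT}, which was adapted to continuous partition problems in \cite{LLS}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}(ii)]
The first inequality follows from $G(1_u)\le F(u)$. For the second, let $v\in\Ccal$ with $G(v)<\infty$.

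\emph{Step 1: a piecewise smooth background.} Divide $\Omega$ into equal cubes $Q$ with side in $(\frac12,1]$, or keep a single cube if the side of $\Omega$ is at most $1$. Let $Q^*$ be the open box formed by $Q$ and the cubes touching it, and let $m_Q$ be the number from Lemma~\ref{lem:poincare} for $Q^*$. Since $G(v;\cdot)$ is superadditive on disjoint open sets, we have $\sum_QG(v;Q^*)\lesssim G(v)$. If $Q$ and $Q'$ touch, integration over $Q$ shows
\[
\omega(m_Q-m_{Q'})\lesssim G(v;Q^*)+G(v;(Q')^*)\,.
\]

Call $Q$ bad if $|m_Q-m_{Q'}|>1$ for some $Q'$ touching it. There are at most $CG(v)$ bad cubes. Let $\Gamma$ be the union of their boundaries. Take a smooth partition of unity $(\zeta_Q)$ on $\Omega$ with $\zeta_Q=0$ outside $Q^*$ and $|\nabla\zeta_Q|\lesssim1$. Define $w=m_Q$ on each bad cube $Q$ and $w=\sum_Q\zeta_Qm_Q$ elsewhere. On a cube $Q$ that is not bad, $|\nabla w|^2+(w-m_Q)^2\lesssim\sum_{Q'}\omega(m_Q-m_{Q'})$, where $Q'$ runs over the touching cubes. Summing over all cubes we obtain
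\begin{equation}\label{eq:background}
\hd^{n-1}(\Gamma)+\int_\Omega|\nabla w|^2\de x+\iint\omega(s-w)\de\mu_x\de x\lesssim G(v)\,.
\end{equation}

\emph{Step 2: soft integer labels.} Choose $\chi\in C_c^\infty((-\frac34,\frac34);[0,1])$ with $\sum_{k\in\Z}\chi(\cdot-k)=1$, so that $\chi=1$ on $[-\frac14,\frac14]$. Put
\[
p_k(x)=\int\chi(s-w(x)-k)\de\mu_x(s)\,.
\]
These functions are nonnegative with sum $1$, and they vanish for $k$ outside a finite set $\mathcal L$. If $\chi(s-w-k)\ne0$, then $(s-w-k)^2\lesssim\omega(s-w)$. Hence \eqref{eq:background} gives
\begin{equation}\label{eq:fidelity}
\sum_k\int_\Omega p_k\,(w+k-g)^2\de x\lesssim G(v)\,.
\end{equation}

For $X_k\in C_c^\infty(\Omega\setminus\Gamma;\R^n)$ with $|X_k|\le1$ consider $\Phi=\frac12\sum_{k\in\mathcal L}\chi(s-w-k)X_k$. Then $|\Phi|\le\frac12$. The derivative $\partial_s\Phi$ is bounded and vanishes for $|s-w|<\frac14$, so $|\partial_s\Phi|^2\lesssim\omega(s-w)$. By \eqref{eq:test} and \eqref{eq:background},
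\[
\frac12\sum_k\int p_k\dv X_k\de x=\iint\big(\dv_x\Phi+\nabla w\cdot\partial_s\Phi\big)\de\mu_x\de x\lesssim G(v)\,.
\]
The jumps across $\Gamma$ add at most $2\hd^{n-1}(\Gamma)$ to the total variation. Thus $\sum_k|Dp_k|(\Omega)\lesssim G(v)$. By reflection and mollification we may assume the $p_k$ to be smooth, at the price of an arbitrarily small additive error in \eqref{eq:fidelity}.

\emph{Step 3: rounding.} Draw independent pairs $(k_j,\lambda_j)$ uniformly from $\mathcal L\times(0,1)$. Let $k(x)=k_j$ for the first $j$ with $p_{k_j}(x)>\lambda_j$. Writing $l=\#\mathcal L$, all points are labelled as soon as each label has been drawn with $\lambda_j<1/l$, which almost surely happens after finitely many steps. The probability of $k(x)=k$ is $p_k(x)$.

A discontinuity point of $k(\cdot)$ lies, for some $j$, in $\{p_{k_j}=\lambda_j\}$ and is still unlabelled before step $j$. For each point the latter event has probability $(1-1/l)^{j-1}$ and is independent of $(k_j,\lambda_j)$. By the coarea formula, the expected $\hd^{n-1}$-measure of the discontinuity set is at most
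\[
\sum_{j\ge1}\Big(1-\frac1l\Big)^{j-1}\frac1l\sum_k\int_\Omega|\nabla p_k|\de x=\sum_k\int_\Omega|\nabla p_k|\de x\lesssim G(v)\,.
\]
The random image $u=w+k(\cdot)$ has $\nabla u=\nabla w$. By \eqref{eq:background} and \eqref{eq:fidelity}, its expected energy is at most $CG(v)$ up to the arbitrarily small error. Hence $\min F\le CG(v)$.
\end{proof}

\begin{remark}[General data terms]
No such bound holds for arbitrary non-convex data terms. On the annulus $\{1<|x|<2\}\subset\R^2$, replace the fidelity term by the constraint $e^{iu/\varepsilon}=e^{i\theta}$, where $\theta\in(0,2\pi)$ is the polar angle. Every feasible image jumps on almost every circle, so $F_0\ge1$. Let $v$ be the average of the functions $1_{\varepsilon(\theta+2\pi j)}$, $j=1,\dots,k$. Their $k$ jump intervals join into a single one, so \eqref{eq:bulk} and \eqref{eq:jump} give $G_0(v)\le2\pi\varepsilon^2\log2+1/k$.
\end{remark}

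\section{Discussion}\label{sec:discussion}
In \cite{BRW}, the regularity of singular sets and the tightness of the lifting appear as two separate issues. For the planar Mumford--Shah functional they turn out to be linked: the lifting is locally tight exactly where the Dirichlet energy is negligible compared with length at small scales. In particular, the theorem of Bonnet and David cannot be proved by a calibration. By Proposition~\ref{prop:local}, a convex functional of $1_u$ that certifies it would have to be nonlocal.

Our results have several limits. The positive direction of Theorem~\ref{thm:characterization} is local, and we do not claim that a minimizer without crack tips is tight in its whole domain. In higher dimensions we only have the necessary conditions of Theorem~\ref{thm:obstruction}. We have not determined the best constant in Theorem~\ref{thm:gap}(ii), nor the minimizer of the lifted problem with crack tip boundary data. Finally, the obstruction relies on the quadratic bulk term, so it makes no statement about the transport network functionals of \cite{BRW}.

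\begin{thebibliography}{PCBC10}

\bibitem[ABD03]{ABD} G.~Alberti, G.~Bouchitt\'e, and G.~Dal Maso. The calibration method for the Mumford--Shah functional and free-discontinuity problems. \emph{Calc. Var. Partial Differential Equations}, 16:299--333, 2003.

\bibitem[AFH03]{AFH} L.~Ambrosio, N.~Fusco, and J.~E. Hutchinson. Higher integrability of the gradient and dimension of the singular set for minimisers of the Mumford--Shah functional. \emph{Calc. Var. Partial Differential Equations}, 16:187--215, 2003.

\bibitem[AFP00]{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

\bibitem[BD01]{BD} A.~Bonnet and G.~David. Cracktip is a global Mumford--Shah minimizer. \emph{Ast\'erisque}, 274, 2001.

\bibitem[BF18]{BF} G.~Bouchitt\'e and I.~Fragal\`a. A duality theory for non-convex problems in the calculus of variations. \emph{Arch. Ration. Mech. Anal.}, 229:361--415, 2018.

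\bibitem[Bra95]{Bra} K.~A. Brakke. Soap films and covering spaces. \emph{J. Geom. Anal.}, 5:445--514, 1995.

\bibitem[BRW18]{BRW} A.~Brancolini, C.~Rossmanith, and B.~Wirth. Optimal micropatterns in 2D transport networks and their relation to image inpainting. \emph{Arch. Ration. Mech. Anal.}, 228:279--308, 2018. arXiv:1601.07402.

\bibitem[Car18]{Car} M.~Carioni. A discrete coarea-type formula for the Mumford--Shah functional in dimension one. \emph{J. Convex Anal.}, 25, 2018.

\bibitem[Cha01]{Cha} A.~Chambolle. Convex representation for lower semicontinuous envelopes of functionals in $L^1$. \emph{J. Convex Anal.}, 8:149--170, 2001.

\bibitem[CP21]{CP} M.~Carioni and A.~Pluda. On different notions of calibrations for minimal partitions and minimal networks in $\R^2$. \emph{Adv. Calc. Var.}, 14, 2021.

\bibitem[Dav96]{Dav} G.~David. $C^1$-arcs for minimizers of the Mumford--Shah functional. \emph{SIAM J. Appl. Math.}, 56:783--888, 1996.

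\bibitem[DF13]{DF13} C.~De Lellis and M.~Focardi. Higher integrability of the gradient for minimizers of the 2d Mumford--Shah energy. \emph{J. Math. Pures Appl.}, 100:391--409, 2013.

\bibitem[DF25]{DF} C.~De Lellis and M.~Focardi. \emph{The Regularity Theory for the Mumford--Shah Functional on the Plane}. EMS Press, 2025.

\bibitem[DMM00]{DMM} G.~Dal Maso, M.~G. Mora, and M.~Morini. Local calibrations for minimizers of the Mumford--Shah functional with rectilinear discontinuity sets. \emph{J. Math. Pures Appl.}, 79:141--162, 2000.

\bibitem[DW20]{DW} C.~Dirks and B.~Wirth. An adaptive finite element approach for lifted branched transport problems. arXiv:2003.13797, 2020.

\bibitem[FHLS20]{FHLS} J.~Fischer, S.~Hensel, T.~Laux, and T.~M. Simon. The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions. arXiv:2003.05478, 2020.

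\bibitem[KT02]{KT} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J. ACM}, 49:616--639, 2002.

\bibitem[LLS13]{LLS} J.~Lellmann, F.~Lenzen, and C.~Schn\"orr. Optimality bounds for a variational relaxation of the image partitioning problem. \emph{J. Math. Imaging Vision}, 47:239--257, 2013.

\bibitem[LM94]{LM} G.~Lawlor and F.~Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.}, 166:55--83, 1994.

\bibitem[MM01]{MM} M.~G. Mora and M.~Morini. Local calibrations for minimizers of the Mumford--Shah functional with a regular discontinuity set. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 18:403--436, 2001.

\bibitem[Mora02]{Mora} M.~G. Mora. Local calibrations for minimizers of the Mumford--Shah functional with a triple junction. \emph{Commun. Contemp. Math.}, 4:297--326, 2002.

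\bibitem[Mori02]{Mor} M.~Morini. Global calibrations for the non-homogeneous Mumford--Shah functional. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 1:603--648, 2002.

\bibitem[MS89]{MS} D.~Mumford and J.~Shah. Optimal approximations by piecewise smooth functions and associated variational problems. \emph{Comm. Pure Appl. Math.}, 42:577--685, 1989.

\bibitem[PCBC09]{PCBC09} T.~Pock, D.~Cremers, H.~Bischof, and A.~Chambolle. An algorithm for minimizing the Mumford--Shah functional. In \emph{IEEE International Conference on Computer Vision}, pages 1133--1140, 2009.

\bibitem[PCBC10]{PCBC10} T.~Pock, D.~Cremers, H.~Bischof, and A.~Chambolle. Global solutions of variational models with convex regularization. \emph{SIAM J. Imaging Sci.}, 3:1122--1145, 2010.

\end{thebibliography}

\end{document}
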